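\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}

\def\eps{\epsilon}
\def\C{\mathbb C}
\def\Q{\mathbf Q}
\def\Z{\mathbf Z}
\def\Qbar{\overline{\Q}}
\def\LL{\mathcal L}
\def\MM{\mathcal M}
\def\PP{\mathcal P}
\def\ee{\mathbf e}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\cond}{cond}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\title{Irrationality of twisted $p$-adic periods for all $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Some twenty years ago Calegari~\cite{Cal} used overconvergent Eisenstein
series to show that three values of Kubota--Leopoldt $L$-functions are
irrational, namely $\zeta_2(3)$, $\zeta_3(3)$, and $L_2(2,\chi)$ for the
character $\chi$ of conductor $4$. Beukers~\cite{Beu} found a second proof
by continued fractions, which also treats the values at $2$ for the odd
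characters of conductor $3$ (with $p=3$) and $8$ (with $p=2$). The list has
since grown to include $\zeta_2(5)$, by Calegari, Dimitrov and
Tang~\cite{CDT} (see also~\cite{LSZ}), and $\zeta_2(7)$ and $\zeta_3(5)$, by
Kilani (see~\cite{Kil} and the account in~\cite{Lai}). As far as we are
aware, the results in the literature which name an irrational $L$-value at
an integer $s\ge2$ cover only finitely many values, all with $p$ small.
For general $p$ there are theorems which find irrational values somewhere
in a range of $s$~\cite{Spr},~\cite{LLS}, and theorems on $p$-adic Hurwitz
zeta values~\cite{Beu},~\cite{Bel},~\cite{KP},~\cite{KP2}. An $L$-value,
however, is in general a long sum of Hurwitz values.

Here we let the character vary. The number $L_p(s,\chi)$ belongs to
$\Q_p(\chi)$, so the right question is whether it belongs to $\Q(\chi)$. If
it does, then so do all its conjugates over $\Q_p$, and by averaging we find
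that many \emph{short} sums of Hurwitz values are algebraic. This use of
conjugates is borrowed from the non-vanishing theorems of
Ferrero--Washington~\cite{FW} and Rohrlich~\cite{Roh}. We interpolate the
short sums by a single transcendental $p$-adic analytic function, whose
values at the integers then have impossibly small height. To exclude such a
function we use Schneider's method~\cite{Sch} in the form of Laurent's
interpolation determinants~\cite{Lau}. For explicit results we use instead
a Hankel determinant whose denominator is estimated one residue class at a
time. That idea comes from Fauzan's work on $\zeta(5)$~\cite{Fau}, as
explained in~\cite{Lai}, and was applied to $p$-adic zeta values by Kilani;
Hankel determinants of linear forms appear earlier in~\cite{Zud}.

We normalize $L_p(s,\chi)$ as in~\cite{Cal}, and call an integer $s\ge 2$
\emph{admissible} for $\chi$ if $\chi(-1)=(-1)^{s-1}$; at the other integers
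$s\ge2$ the value is zero. Our first result (Theorem~\ref{thm:all}) is that
for \emph{every} prime $p$ and every finite set of primes $S$ there is a
$\delta>0$ such that, for $\chi$ unramified outside $S$,
$$L_p(s,\chi)\notin\Q(\chi)\quad\text{for all admissible }
s\le\cond(\chi)^{\delta}.$$
Thus for each $p$, $S$ and $s$ there are only finitely many exceptional
characters. Our second result (Theorem~\ref{thm:small}) is that for $p=2$
or $3$ and $\chi$ of conductor $p^k$ the same conclusion holds for all
admissible
$$s\le\max\{2^{k-1},4\}\quad(p=2),\qquad s\le\max\{3^{k-1},3\}\quad(p=3).$$
In particular, Calegari's theorems extend to every character of $p$-power
conductor, without exception. We obtain no new irrational value of
$\zeta_p$ itself.

\section{Preliminary Remarks and Definitions}

\subsection{Analytic Functions with Values of Small Height}

Fix embeddings $\Qbar\subset\Qbar_p\subset\C_p$. We write $\|\cdot\|_p$ for
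the usual absolute value on $\C_p$, $|\cdot|$ for the one on $\C$, and $h$
for the absolute logarithmic Weil height. Let $\C_p\langle x\rangle$ be the
ring of power series converging for $\|x\|_p\le1$. Its Gauss norm is
multiplicative, and a non-zero element has finitely many zeros in the closed
unit disc.

\begin{lemma}[Criterion for algebraicity]\label{lem:crit}
Let $E\subset\Qbar$ be a Galois extension of $\Q$, possibly infinite, with
only finitely many places above $p$. There is a $\tau>0$, depending only on
$p$ and $E$, with the following property. If $\Phi\in\C_p\langle x\rangle$
satisfies
$$\Phi(n)\in E,\qquad h(\Phi(n))\le\tau n+O(1)\qquad(n=0,1,2,\ldots),$$
where the implied constant may depend on $\Phi$, then $\Phi$ is algebraic
over $\C_p(x)$.
\end{lemma}

\begin{proof}
Let $g$ be the number of places above $p$. These places are conjugate, so
\begin{equation}\label{eq:liouville}
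\log\|\alpha\|_p\ge-g\,h(\alpha)\qquad(\alpha\in E^\times).
\end{equation}
Put $c=(\log p)/(p-1)$. Choose an integer $m\ge3$, and then $\tau>0$, so that
\begin{equation}\label{eq:choice}
g\left(\frac{1+2\log m}{m}+m\tau\right)<c\left(1-\frac2m\right).
\end{equation}
Suppose that $\Phi$ is transcendental, and let $d\to\infty$. The $N=md$
functions $\binom xi\Phi^j$, with $0\le i<d$ and $0\le j<m$, are linearly
independent and have Gauss norm at most $e^{cd+O(1)}$.

Let $n_1\ge0$ be the first integer at which they do not all vanish. Let
$\Psi_1$ be one whose value at $n_1$ is $p$-adically largest, and subtract
multiples of $\Psi_1$ from the others to make them vanish at $n_1$. The
multipliers have absolute value at most $1$, so the bound on the Gauss norm
is preserved. Repeating this with the remaining functions, we obtain
$\Psi_1,\ldots,\Psi_N$ and integers $n_1<\cdots<n_N$ such that $\Psi_k$
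vanishes at $0,1,\ldots,n_k-1$ but not at $n_k$. Thus
$$\Delta=\det\left(\binom{n_k}{i}\Phi(n_k)^j\right)_{k,(i,j)}
=\pm\prod_{k}\Psi_k(n_k)$$
is a non-zero element of $E$. Put $\Sigma=\sum n_k$. Then
$\Sigma\ge N(N-1)/2$, so $Nd\le(2/m+o(1))\Sigma$. Since $\Psi_k$ is
divisible by $x(x-1)\cdots(x-n_k+1)$, we have
$\|\Psi_k(n_k)\|_p\le\|n_k!\|_p\,e^{cd+O(1)}$. As
$\log\|n!\|_p=-cn+O(\log(n+1))$, this gives
$$\log\|\Delta\|_p\le-\left(c\left(1-\frac2m\right)+o(1)\right)\Sigma .$$
On the other hand $\binom ni\le m^i(1+1/m)^n\le m^de^{n/m}$ for $i<d$, and so
$$h(\Delta)\le\log N!+\sum_k\left(d\log m+\frac{n_k}m+m\,h(\Phi(n_k))\right)
\le\left(\frac{1+2\log m}m+m\tau+o(1)\right)\Sigma .$$
These two bounds contradict~\eqref{eq:liouville} and~\eqref{eq:choice}.
\end{proof}

The heights in our application are small because of the following estimate,
which is a weak form of the result of~\cite{BKS}.

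\begin{lemma}\label{lem:lcm}
Fix $F\ge1$ and $u$ prime to $F$. As $X\to\infty$, the logarithm of the least
common multiple of the integers $0<y\le X$ with $y\equiv u\bmod F$ is at most
$(1+\log F+o(1))X/\varphi(F)$.
\end{lemma}

\begin{proof}
The primes $\ell\le\sqrt X$ contribute $o(X)$. A larger prime occurs at most
once, and only if $\ell\le X/j$, where $j\le F$ is the least positive solution
of $j\ell\equiv u\bmod F$. Sum over $j$, using the prime number theorem for
arithmetic progressions.
\end{proof}

\subsection{Hurwitz Series and $p$-adic $L$-Values}

Define the Bernoulli numbers by $z/(e^z-1)=\sum B_jz^j/j!$. For an integer
$s\ge2$ let
\begin{equation}\label{eq:Z}
Z_s(t)=\frac1{s-1}\sum_{j=0}^\infty\binom{1-s}{j}B_j\,t^{1-s-j}.
\end{equation}
The coefficients are $p$-adically bounded by the von Staudt--Clausen theorem,
so the series converges for $\|t\|_p>1$. It is the result of applying
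$\partial/(e^{\partial}-1)$ to $t^{1-s}/(s-1)$, where $\partial=d/dt$, and
therefore
\begin{equation}\label{eq:diff}
Z_s(t)-Z_s(t+1)=t^{-s}.
\end{equation}
This equation has only one solution in $t^{-1}\Q[[t^{-1}]]$, from which it
follows that
\begin{equation}\label{eq:refl}
Z_s(1-t)=(-1)^{s-1}Z_s(t),\qquad
\sum_{m=0}^{p-1}Z_s\left(\frac{t+m}p\right)=p^sZ_s(t).
\end{equation}
Let $\chi$ be a primitive Dirichlet character, let $F$ be the least common
multiple of $p$ and $\cond(\chi)$, and let $G=(\Z/F\Z)^\times$. Writing
$\{\cdot\}$ for the fractional part, we have
\begin{equation}\label{eq:L}
L_p(s,\chi)=F^{-s}\sum_{a\in G}\chi(a)Z_s(\{a/F\}).
\end{equation}
By~\eqref{eq:refl} this is unchanged if $F$ is multiplied by a power of $p$,
and it vanishes if $s$ is not admissible. The reader may take~\eqref{eq:L} as
the definition. In the notation of~\cite[Theorem 5.11]{Was} it is
$L_p(s,\chi\omega^{1-s})$, where $\omega$ is the Teichm\"uller character, and
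for trivial $\chi$ it is $\zeta_p(s)$.

\begin{lemma}\label{lem:average}
Let $E\subset\Qbar$ be a Galois extension of $\Q$ containing the values of
$\chi$ and a number field $K$, and let $Z$ be a $K$-linear combination of the
series $Z_s$. Let $w\ge1$ be such that every $\chi^{1+jw}$, $j\in\Z$, is
conjugate to $\chi$ over $K\Q_p$, and let $H\subset G$ be the kernel of
$\chi^w$. If $\sum_{a\in G}\chi(a)Z(\{a/F\})\in E$, then
$$Y(u):=\sum_{b\in H}\chi(b)Z(\{ub/F\})\in E\qquad\text{for every }u\in G.$$
\end{lemma}

\begin{proof}
For a character $\psi$ of $G$ put $\Lambda(\psi)=\sum_a\psi(a)Z(\{a/F\})$.
The characters which agree with $\chi$ on $H$ are exactly the $\chi^{1+jw}$.
Since $Z(\{a/F\})\in K\Q_p$, for each of them $\Lambda(\psi)$ is a conjugate
of $\Lambda(\chi)$, and so lies in $E$. By orthogonality, $Y(u)$ is the
average of $\psi(u)^{-1}\Lambda(\psi)$ over these characters.
\end{proof}

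\section{The irrationality of $L_p(s,\chi)$ for large conductor}

Let $p$ be any prime. Fix a finite set of primes $S$ and a number field $K$.
Enlarging them, we assume that $2,p\in S$ and that $K/\Q$ is Galois. Let $S'$
be the set of primes dividing $\prod_{\ell\in S}\ell(\ell-1)$, let $\mu$ be
the group of roots of unity whose order is a product of primes in $S'$, and
put $E=K(\mu)$. Every character unramified outside $S$ has its non-zero
values in $\mu$.

\subsection{The auxiliary function}

The image of $\Gal(\Qbar_p/\Q_p)$ in
$\mathrm{Aut}(\mu)=\prod_{\ell\in S'}\Z_\ell^\times$ is the product of
$\Z_p^\times$ and the closed subgroup generated by $p$ in the other factors.
This image is open. Indeed, some power of $p$ lies in
$\prod_{\ell\in S',\,\ell\ne p}(1+2\ell\Z_\ell)$ and is non-trivial in each
factor, and the factors are procyclic pro-$\ell$ groups for distinct $\ell$.
The image of $\Gal(\Qbar_p/K\Q_p)$ is therefore open too. This has two
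consequences. First, $E$ has finitely many places above $p$; let $\tau$ be
the constant of Lemma~\ref{lem:crit}. Second, there is an even integer $w$
which satisfies the hypothesis of Lemma~\ref{lem:average} for all $\chi$
unramified outside $S$ at once.

Let $\chi$ be such a character, with $F$, $G$, $H$ as above, and put
$N_0=2\prod_{\ell\in S}\ell$. The kernel of the reduction map from $G$ to
$(\Z/\gcd(F,N_0)\Z)^\times$ is cyclic. Its subgroups of prime order are of
the form $1+(F/\ell)\Z$ with $\ell^2\mid F$, and $\chi$ is non-trivial on
each of these because it is primitive. So $\chi$ is injective on this kernel,
$\#\ker\chi\le N_0$, and
$$\#H\le r:=wN_0 .$$
The bound $r$ does not depend on $\chi$.

From now on $F$ is large in terms of $p$, $S$ and $K$. Suppose that
\begin{equation}\label{eq:hyp}
\sum_{j\le s}c_jL_p(j,\chi)\in E,\qquad c_j\in K,\quad c_s\ne0,\quad
s\le F^{1/(3r)},
\end{equation}
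where $s$ and the indices $j$ are admissible. Put $Z=\sum c_jF^{-j}Z_j$. By
Lemma~\ref{lem:average}, $Y(u)\in E$ for all $u\in G$.

Let $Q=\lfloor F^{1/(2r)}\rfloor$. By Dirichlet's theorem on simultaneous
approximation there is an integer $1\le a'\le Q^r\le\sqrt F$ such that
$a'N_0b/F$ is within $1/Q$ of an integer for every $b\in H$. Put $a=a'N_0$,
and let $a_b$ be the residue of $ab$ modulo $F$ of least absolute value. Then
$$0<|a_b|\le F/Q,\qquad p\mid a_b,\qquad a_{-b}=-a_b .$$
Here $-1\in H$ because $w$ is even. Let $H^+$ be the set of $b\in H$ with
$a_b>0$, represented by integers $0<b<F$, and define
$$\Phi(x)=\sum_{b\in H^+}\chi(b)\,Z\left(\frac{b+a_bx}{F}\right).$$
Each $F/(b+a_bx)$ is an element of $\C_p\langle x\rangle$ of Gauss norm less
than $1$, so $\Phi\in\C_p\langle x\rangle$.

\begin{lemma}\label{lem:height}
For all integers $n\ge0$ we have $\Phi(n)\in E$ and
$h(\Phi(n))\le\tau n+O(1)$.
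\end{lemma}

\begin{proof}
Every prime factor of $F$ divides $a$, so $1+an\in G$, and
$b+a_bn\equiv b(1+an)\bmod F$. By~\eqref{eq:refl} the terms $b$ and $-b$ of
$Y(u)$ are equal. Hence by~\eqref{eq:diff}
$$\Phi(n)=\frac12Y(1+an)-\sum_{b\in H^+}\chi(b)\sum_jc_j
\sum_{\substack{0<y<b+a_bn\\ y\equiv b+a_bn\bmod F}}\frac1{y^j}\ \in E .$$
There are only finitely many numbers $Y(u)$, and $j\ge2$, so the complex
conjugates of $\Phi(n)$ are bounded independently of $n$. For the
denominators we apply Lemma~\ref{lem:lcm} to each $b$, with $X=F(1+n/Q)$.
Since $F/\varphi(F)\le N_0$, we obtain
$$h(\Phi(n))\le\frac{rsN_0(2+\log F)}{Q}\,n+O(1).$$
As $s\le F^{1/(3r)}$, the coefficient of $n$ is less than $\tau$ for large $F$.
\end{proof}

\subsection{Transcendence of the auxiliary function}

\begin{lemma}\label{lem:trans}
The function $\Phi$ is transcendental over $\C_p(x)$.
\end{lemma}

\begin{proof}
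By~\eqref{eq:diff}, the difference $\Phi(x+F)-\Phi(x)$ is the rational function
$$R(x)=-\sum_{b\in H^+}\chi(b)\sum_{i=0}^{a_b-1}\sum_j
\frac{c_j}{(b+iF+a_bx)^j}.$$
Suppose that $\Phi$ is algebraic, with minimal polynomial
$T^d+A(x)T^{d-1}+\cdots$. The minimal polynomial of $\Phi(x+F)=\Phi+R$ can be
obtained either by replacing $x$ by $x+F$ or by replacing $T$ by $T-R$.
Therefore $A(x+F)-A(x)=-dR(x)$.

Let $\ee$ be an isomorphism from $\Q/\Z$ to the roots of unity in $\Qbar$.
Given a rational function and an integer $m$, multiply the coefficient of
$(x+\alpha)^{-s}$ in its partial fraction expansion by $\ee(m\alpha/F)$, and
sum over $\alpha\in\Q$. The result is the same for $A(x+F)$ as for $A(x)$, so
it is zero for $R$. Carrying out the sum over $i$, we find that
\begin{equation}\label{eq:fourier}
\sum_{b\in H^+,\ a_b\mid m}\chi(b)\,a_b^{1-s}\,
\ee\left(\frac{mb}{a_bF}\right)=0\qquad\text{for all }m.
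\end{equation}
Choose $b_0\in H^+$ with $a_{b_0}$ minimal, and take $m=ka_{b_0}$ with
$1\le k\le r$. If $b$ occurs in~\eqref{eq:fourier}, then $m=k'a_b$ with
$1\le k'\le k$. It follows that $k'b\equiv kb_0$ modulo $F_1=F/\gcd(a,F)$,
and hence that $k'^{\,\#H}\equiv k^{\#H}\bmod F_1$. But
$F_1\ge\sqrt F/N_0>r^r$ for large $F$, so $k'=k$. Thus~\eqref{eq:fourier}
becomes
$$\sum_{b\in H^+,\ a_b=a_{b_0}}\chi(b)\,\ee(b/F)^k=0\qquad(1\le k\le r).$$
The sum is non-empty, it has at most $r$ terms, and the $\ee(b/F)$ are
distinct. This contradicts the non-vanishing of the Vandermonde determinant.
\end{proof}

We can now prove our first result, in which $S$ and $K$ are again arbitrary.

\begin{theorem}\label{thm:all}
Let $p$ be a prime, $S$ a finite set of primes and $K$ a number field. Let
$K_S$ be the field generated over $K$ by the values of all Dirichlet
characters unramified outside $S$. There is a $\delta>0$ such that, for every
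primitive character $\chi$ unramified outside $S$,
$$L_p(s,\chi)\notin K_S\quad\text{for all admissible }s\le\cond(\chi)^\delta .$$
More generally, no non-trivial $K$-linear combination of these values
\textup(for the given $\chi$\textup) lies in $K_S$. In particular, for each
$s\ge2$ we have $L_p(s,\chi)\notin\Q(\chi)$ for all but finitely many $\chi$
unramified outside $S$ with $\chi(-1)=(-1)^{s-1}$.
\end{theorem}

\begin{proof}
Enlarge $S$ and $K$ as above, so that $K_S\subset E$. By
Lemmas~\ref{lem:crit},~\ref{lem:height} and~\ref{lem:trans}, the
relation~\eqref{eq:hyp} is impossible once $F$ exceeds some constant
$C=C(p,S,K)$. Choose $0<\delta\le1/(3r)$ with $C^\delta<2$, so that the
statement is empty when $\cond(\chi)\le C$.
\end{proof}

\section{Characters of $2$-power and $3$-power conductor}

In this section $p=2$ or $3$, and $E=\Q(\mu_{p^\infty})$, which has a single
place above $p$. Let $\chi$ have conductor $p^k$ with $k\ge0$, and put
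$$q=\max\{2^{k-1},4\}\quad(p=2),\qquad q=\max\{3^{k-1},3\}\quad(p=3).$$
Either $\chi$ has conductor $pq$, or $q\in\{3,4\}$ and the conductor divides
$q$. Let $\eps=\chi(1+q)$. This is a primitive $p$th root of unity in the
first case, and is $1$ in the second. Fix an admissible $s\le q$, and suppose
that $L_p(s,\chi)\in E$. Implied constants may depend on $\chi$ and $s$, and
$z_+$ means $\max\{z,0\}$.

\subsection{A Hankel determinant}

Consider the series
$$f(t)=p^{-s}\sum_{m=0}^{p-1}\eps^mZ_s\left(\frac{t+m}p\right)
\in t^{-1}\Q(\eps)[[t^{-1}]].$$
It has $p$-adically bounded coefficients, it equals $Z_s$ if $\eps=1$, and
\begin{equation}\label{eq:fdiff}
f(t)-\eps f(t+1)=t^{-s}.
\end{equation}

\begin{lemma}\label{lem:values}
We have $f(u/q)\in E$ for every integer $u$ prime to $p$.
\end{lemma}

\begin{proof}
If $\eps=1$ then $L_p(s,\chi)=2q^{-s}Z_s(1/q)$ and $u\equiv\pm1\bmod q$, so
this follows from~\eqref{eq:diff} and~\eqref{eq:refl}. Otherwise $F=pq$, and
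$G$ is the product of $\{\pm1\}$ and a cyclic $p$-group on which $\chi$ is
injective. Lemma~\ref{lem:average} applies with $K=\Q$ and $Z=Z_s$, taking
$w=2$ if $p=2$ and $w=6$ if $p=3$, and $H$ consists of the classes
$\pm(1+mq)$. For $u\equiv1\bmod p$, equations~\eqref{eq:diff}
and~\eqref{eq:refl} show that $Y(u)-2p^sf(u/q)\in E$. For $p=3$ and
$u\equiv-1\bmod3$ the same holds when $Y$ is formed with the conjugate
character $\chi^{-1}$.
\end{proof}

List the integers prime to $p$ as $x_1,x_2,\ldots$ in order of increasing
absolute value, and put $t_j=x_j/q$. By~\eqref{eq:fdiff}, $f(t_j)$ is a sum,
with roots of unity as coefficients, of one of the numbers $f(u/q)$, $0<u<q$,
and of distinct terms
\begin{equation}\label{eq:terms}
(q/y)^s,\qquad 0<y\le|x_j|,\quad y\equiv|x_j|\bmod q .
\end{equation}
Let $n$ be large, and put
$$\xi=\frac{p}{2(p-1)},\qquad X=\xi n+1,\qquad D(t)=\prod_{j=1}^n(t-t_j),
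\qquad V=\prod_{i<j\le n}(t_j-t_i).$$
Then $|x_j|\le X$ for $j\le n$, and $n\le2X$.

For a polynomial $P$, let $\LL(P)$ be the coefficient of $t^{-1}$ in $Pf$,
and let $P^*$ be the polynomial part of $Pf$, so that
$P^*(y)=\LL\bigl((P(y)-P(t))/(y-t)\bigr)$. Extend $\LL$ to $D^{-1}E[t]$ by
setting $\LL(1/(t_j-t))=f(t_j)$. Our determinant is
$$\Delta_n=\det\bigl(\LL(t^{i+j}/D)\bigr)_{0\le i,j<n}\in E .$$
It has a second description. Identify the polynomials of degree less than
$n$ with $E[t]/(D)$. Let $\MM$ be the operator on this space which multiplies
the value at $t_j$ by $f(t_j)$, and let $\PP$ be the operator $P\mapsto P^*$.
The basis $D/(t-t_j)$ has determinant $\pm V$ with respect to the monomials.
Using it for the columns, we get
\begin{equation}\label{eq:second}
\pm\Delta_n=V^{-1}\det\bigl(t_j^if(t_j)-(t^i)^*(t_j)\bigr)_{i,j}
=\det(\MM-\PP).
\end{equation}

\begin{lemma}\label{lem:nonzero}
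There are infinitely many $n$ with $\Delta_n\ne0$.
\end{lemma}

\begin{proof}
We adapt Kronecker's argument for ordinary Hankel determinants. If the lemma
is false, then by~\eqref{eq:second} there is for every large $n$ a polynomial
$P_n\ne0$ of degree less than $n$ such that $R_n=P_nf-P_n^*$ vanishes at
$t_1,\ldots,t_n$. Since $R_n\in t^{-1}E[[t^{-1}]]$, the polynomial
$$P_nP_{n+1}^*-P_{n+1}P_n^*=P_{n+1}R_n-P_nR_{n+1}$$
has degree less than $n$. It has $n$ zeros, so it is zero. Hence $P_n^*/P_n$
is a fixed fraction $A_0/A_1$ in lowest terms, and $R_n=S_n(A_1f-A_0)$ for
non-zero polynomials $S_n$. Now $f$ is not a rational function, since the
left side of~\eqref{eq:fdiff} would then have at least two distinct poles.
So $A_1f-A_0\ne0$, and its order at infinity bounds the degrees of the $S_n$.
Then $A_1f-A_0$ has infinitely many zeros with $\|t\|_p=q$, which is
impossible.
\end{proof}

To compute $\LL(P)$, write $P(t)=U(t)-\eps U(t-1)$ with $U$ a polynomial of
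degree at most $\deg P+1$. The residue at infinity is invariant under
translation, so~\eqref{eq:fdiff} gives
\begin{equation}\label{eq:U}
\LL(P)=\text{the coefficient of $t^{s-1}$ in }U .
\end{equation}
Below, $\ell$ is a prime and $v$ is any valuation of $E$ with $v(\ell)=1$.

\begin{lemma}\label{lem:moments}
Let $P\in\Q[t]$ have degree less than $N$, with $v(P(m))\ge0$ for all
$m\in\Z$. Then
$v(\LL(P))\ge-(s-1)\bigl(\lfloor\log N/\log\ell\rfloor+v(p)\bigr)$.
\end{lemma}

\begin{proof}
For integers $i\ge0$ we have $U(pi)-U(0)=\sum_{m=1}^{pi}\eps^{-m}P(m)$. So
$U(pt)-U(0)$ is a $v$-integral combination of the polynomials
$\binom ti=\frac ti\prod_{0<j<i}\bigl(\frac tj-1\bigr)$ with $1\le i\le N$.
Now use~\eqref{eq:U}.
\end{proof}

\subsection{The $p$-adic and Archimedean estimates}

\begin{lemma}\label{lem:padic}
We have
$\displaystyle \log\|\Delta_n\|_p\le
-\Bigl(\log q+\frac{\log p}{p-1}+o(1)\Bigr)n^2$.
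\end{lemma}

\begin{proof}
The numbers $\LL(t^i)$ are $p$-adically bounded, so $\LL$ extends by
continuity from the polynomials to $\C_p\langle t\rangle$. This extension
sends $1/(t_j-t)$ to $f(t_j)$, and thus agrees with ours. Since
$\|t_j\|_p=q$, the coefficient of $t^m$ in $1/D$ has absolute value at most
$q^{-n-m}$. By Lemma~\ref{lem:moments},
$$\left\|\LL\left(\binom ti\binom tj\frac1D\right)\right\|_p
\le\max_{m\ge0}\,q^{-n-m}\bigl(p(2n+m)\bigr)^{s-1}=O(n^{s-1}q^{-n})
\qquad(i,j<n).$$
Finally, $\Delta_n$ is $\prod_{i<n}i!^2$ times the determinant with these
entries.
\end{proof}

\begin{lemma}\label{lem:arch}
Let $d\in\{1,p\}$ be the order of $\eps$. For every embedding of $E$ in $\C$,
$$\log|\Delta_n|\le\left(\frac38-\frac{\log4}{4}
+\frac14\log\max\left\{1,\frac{d\varphi(q)}\pi\right\}+o(1)\right)n^2 .$$
\end{lemma}

\begin{proof}
By~\eqref{eq:terms} the numbers $|f(t_j)|$ are bounded. The complex function
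$W(t)=\sum_{m\in\Z}\eps^m(t+m)^{-s}$ satisfies $\eps W(t+1)=W(t)$. It has
period $d$ and tends to $0$ as $|\mathrm{Im}\,t|\to\infty$, so it is
$O(e^{-2\pi|\mathrm{Im}\,t|/d})$ there. For $P$ and $U$ as in~\eqref{eq:U},
the residue theorem gives
\begin{equation}\label{eq:integral}
\frac1{2\pi i}\int_{\mathrm{Re}\,t=1/2}PW\,dt
=\frac1{2\pi i}\left(\int_{\mathrm{Re}\,t=1/2}-\int_{\mathrm{Re}\,t=-1/2}\right)
UW\,dt=\LL(P).
\end{equation}
Put
$$T=1+\frac{n}{2\varphi(q)}\max\left\{1,\frac{d\varphi(q)}{\pi}\right\}.$$
The interval $[\frac12-T,\frac12+T]$ contains $t_1,\ldots,t_n$, and
$n/T\le2\pi/d$. Let $C_a$ be the monic Chebyshev polynomial of degree $a$ for
this interval. Then $|C_a|\le2(T/2)^a$ on the interval, and
$|C_a(\frac12+iy)|\le2(T/2)^ae^{a|y|/T}$ for real $y$.

Write $D=D_1D_2$ by sorting the $x_j$ according to their class modulo $4$ if
$p=2$, or modulo $3$ if $p=3$. The roots of $D_\nu$ form an arithmetic
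progression of length $n_\nu=n/2+O(1)$ and difference $2/\varphi(q)$. By
Stirling's formula, their Vandermonde determinant $V_\nu$ satisfies
\begin{equation}\label{eq:vander}
\log|V_\nu|=\frac{n^2}8\left(\log\frac n{\varphi(q)}-\frac32\right)+o(n^2).
\end{equation}
Let $u_\nu$ run through the functions $1/(t-y)$ with $D_\nu(y)=0$, to which
we assign weight $0$, and the polynomials $C_a$ with $a<n-n_\nu$, to which we
assign weight $a$. The products $D_\nu u_\nu$ form a basis of the polynomials
of degree less than $n$, of determinant $\pm V_\nu$. Therefore
$$\det\bigl(\LL(u_1u_2)\bigr)=\pm V_1V_2\Delta_n .$$

We claim that an entry with weights $a$ and $b$ is $O(n(T/2)^{a+b})$. If
neither factor is a polynomial, use partial fractions and the fact that the
$t_j$ are at least $1/q$ apart. If both are, use~\eqref{eq:integral}: as
$a+b\le n-2$, the integral of $\exp((a+b)|y|/T-2\pi|y|/d)$ over the real line
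is $O(n)$. In the mixed case write
$$\LL\left(\frac{C_a}{t-t_j}\right)=-C_a(t_j)f(t_j)
+\LL\left(\frac{C_a(t)-C_a(t_j)}{t-t_j}\right)$$
and use~\eqref{eq:integral} again, noting that $|t_j-\frac12|\ge1/(2q)$. This
proves the claim. It follows that
$\log|V_1V_2\Delta_n|\le\frac14n^2\log(T/2)+O(n\log n)$, which
with~\eqref{eq:vander} gives the lemma.
\end{proof}

\subsection{Denominators}

For a modulus $m$ prime to $p$, let $n_c$ be the number of $j\le n$ with
$t_j\equiv c\bmod m$. The set $\{x_1,\ldots,x_n\}$ is an interval of integers
with the multiples of $p$ removed. For each of these two arithmetic
progressions, the number of terms in a class modulo $m$ takes at most two
consecutive values, and so has variance at most $1/4$. Hence
\begin{equation}\label{eq:variance}
\sum_{c\bmod m}n_c^2\le\frac{n^2}m+m .
\end{equation}
Let $M_v$ be the number of $j\le n$ with $v(f(t_j))<0$.

\begin{lemma}\label{lem:local}
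Let $\ell\ne p$. If $\ell\le\sqrt{2X}$, then
$-v(\Delta_n)\log\ell\le O(n\log n)$. If $\ell>\sqrt{2X}$ and $n$ is large,
then
\begin{align}
-v(\Delta_n)&\le sn+\ell/2,\label{eq:first}\\
-v(\Delta_n)&\le sM_v+\sum_{c\bmod\ell}\left\lfloor\frac{n_c^2}4\right\rfloor
+\begin{cases}(n-(s-1)\ell)_+&\text{if }\eps=1,\\0&\text{if }\eps\ne1.\end{cases}
\label{eq:fine}
\end{align}
\end{lemma}

\begin{proof}
Put $\kappa=\lfloor\log(2X)/\log\ell\rfloor$, and let $P=\binom ti$ with
$i<n$. For $y\in\Z_\ell$, Newton's formula expresses $(P(y+z)-P(y))/z$ as a
$\Z_\ell$-combination of the polynomials $\frac1m\binom{z-1}{m-1}$ with
$0<m<n$. So $v(P^*(t_j))\ge-s\kappa$ by Lemma~\ref{lem:moments}.
By~\eqref{eq:terms} we also have $v(P(t_j)f(t_j))\ge-s\kappa$, apart from a
bounded loss at finitely many $\ell$. By~\eqref{eq:second}, $\pm\Delta_n$ is
the determinant of the numbers $P(t_j)f(t_j)-P^*(t_j)$ divided by
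$V/\prod_{i<n}i!$. Now $\prod_{i<n}i!$ is the Vandermonde determinant of
$1,\ldots,n$. Counting congruent pairs modulo each power of $\ell$ and
using~\eqref{eq:variance}, we find
$$v\Bigl(V\Big/\prod_{i<n}i!\Bigr)\le\frac12\sum_{a=1}^{\kappa}\ell^a .$$
This proves the first assertion and~\eqref{eq:first}.

For~\eqref{eq:fine}, expand $\det(\MM-\PP)$ in the monomial basis as a sum of
products of a minor of $\MM$ and a minor of $\PP$. Let $\mathcal O$ be the
valuation ring of $v$. The least valuation of a minor of $\MM$ is the same in
every basis of
$$\mathcal O[t]/(D)=\bigoplus_{c\bmod\ell}\mathcal O[t]/(D_{(c)}),\qquad
D_{(c)}=\prod_{t_j\equiv c}(t-t_j),$$
and $\MM$ is block diagonal for this decomposition. Consider one block. As
$\ell^2>2X$, the numbers $(t_j-c)/\ell$ are distinct modulo $\ell$. So in the
basis $((t-c)/\ell)^i$, $0\le i<n_c$, the block is conjugate under
$\mathrm{GL}_{n_c}(\mathcal O)$ to the diagonal matrix of the $f(t_j)$. Its
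minors in this basis therefore have valuation at least $-s$ times the number
of non-integral $f(t_j)$ in the block. Passing to the basis $(t-c)^i$ changes
the valuation of an $m\times m$ minor by at most
$m(n_c-m)\le\lfloor n_c^2/4\rfloor$. This accounts for the first two terms
of~\eqref{eq:fine}.

The non-zero entries in the column of $\PP$ belonging to $t^i$ are among the
$\LL(t^m)$ with $m<i$. If $\eps\ne1$ these are integral by~\eqref{eq:U},
because $U\mapsto U(t)-\eps U(t-1)$ is triangular with the unit $1-\eps$ on
the diagonal. If $\eps=1$, then~\eqref{eq:Z} gives
$$\LL(t^{j+s-2})=\pm\frac{(j+1)(j+2)\cdots(j+s-2)}{(s-1)!}\,B_j .$$
We may assume $\ell>s$. We have $v(B_j)\ge0$ unless $j=m(\ell-1)$ with
$m\ge1$, in which case $v(B_j)=-1$. If $m\le s-2$, the factor $j+m=m\ell$
cancels this denominator. So only the columns with $i\ge(s-1)\ell$ can fail
to be integral, and their valuation is at least $-1$. This gives the last
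term.
\end{proof}

Let $\eta_q=\sum 1/j$, the sum being over $0<j<q$ with $p\nmid j$, and put
$\lambda_0=2/(3q)$.

\begin{lemma}\label{lem:sum}
As $n\to\infty$,
$$\frac1{n^2}\sum_{\ell\ne p}\max_{v\mid\ell}\bigl(-v(\Delta_n)\bigr)\log\ell
\le\frac sq\left(\xi^2\eta_q+\frac1{9\xi}\right)+\frac14\log\frac{3q}4
+\frac14+\beta+o(1),$$
where $\beta=(1-(s-1)\lambda_0)^2/(2s-2)$ if $\eps=1$, and $\beta=0$ otherwise.
\end{lemma}

\begin{proof}
The primes $\ell\le\sqrt{2X}$ contribute $o(1)$, and the right side
of~\eqref{eq:fine} is zero for $\ell>2X$. For the remaining primes write
$\ell=\lambda n$. We use~\eqref{eq:first} if $\lambda\le\lambda_0$
and~\eqref{eq:fine} otherwise. By the prime number theorem, a bound
$n\phi(\lambda)+O(1)$ contributes $\int\phi(\lambda)\,d\lambda+o(1)$.

By~\eqref{eq:terms}, if $f(t_i)$ is not integral then there is a $0<j<q$,
prime to $p$, with $j\ell\le|x_i|$ and $j\ell\equiv|x_i|\bmod q$. Thus
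$M_v\le nM(\lambda)+O(1)$, where
$$M(\lambda)=\frac2q\sum_{0<j<q,\ p\nmid j}(\xi-j\lambda)_+ .$$
We have $\int_0^\infty M=\xi^2\eta_q/q$, and
$M(\lambda)=1-\varphi(q)\lambda$ for $\lambda\le\lambda_0$. So the terms $sn$
and $sM_v$ together contribute
$$s\left(\lambda_0+\int_{\lambda_0}^\infty M\right)
=s\left(\frac{\xi^2\eta_q}q+\frac{\varphi(q)\lambda_0^2}2\right)
=\frac sq\left(\xi^2\eta_q+\frac1{9\xi}\right).$$
For $\lambda\le1/2$ we use~\eqref{eq:variance}. In this range the terms
$\ell/2$ and $\sum\lfloor n_c^2/4\rfloor$ contribute at most
$$\int_0^{1/2}\frac\lambda2\,d\lambda+\int_{\lambda_0}^{1/2}\frac{d\lambda}{4\lambda}
=\frac1{16}+\frac14\log\frac{3q}4 .$$
For $\lambda>1/2$ we bound $\sum\lfloor n_c^2/4\rfloor$ by the number
$\sum\binom{n_c}2$ of congruent pairs. Up to $O(1)$ this is $n(1-\lambda)_+$
if $p=2$, and $\frac n3(\frac32-\lambda)_++\frac n3(\frac32-2\lambda)_+$ if
$p=3$. The contributions are $1/8$ and $3/16$, so at most $3/16$ in both
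cases. The last term of~\eqref{eq:fine} contributes $\beta$.
\end{proof}

The product formula now yields our second result.

\begin{theorem}\label{thm:small}
Let $p=2$ or $3$, and let $\chi$ be a primitive character of conductor $p^k$,
$k\ge0$. Let $s$ be admissible, with $s\le\max\{2^{k-1},4\}$ if $p=2$ and
$s\le\max\{3^{k-1},3\}$ if $p=3$. Then
$L_p(s,\chi)\notin\Q(\mu_{p^\infty})$. In particular
$L_p(s,\chi)\notin\Q(\chi)$.
\end{theorem}

\begin{proof}
Suppose not. The $\Delta_n$ lie in a fixed number field with one place above
$p$. Apply the product formula to the non-zero $\Delta_n$ provided by
Lemma~\ref{lem:nonzero}. Lemmas~\ref{lem:padic},~\ref{lem:arch}
and~\ref{lem:sum} give
\begin{equation}\label{eq:final}
\log q+\frac{\log p}{p-1}\le\frac sq\left(\xi^2\eta_q+\frac1{9\xi}\right)
+\frac14\log\frac{3q}{16}+\frac58+\gamma ,
\end{equation}
where $\gamma=\frac14\log((p-1)q/\pi)$ if $\eps\ne1$, and $\gamma=\beta$ if
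$\eps=1$ (in which case $\varphi(q)=2<\pi$).

For $q=4$ we have $\xi=1$ and $\eta_q=4/3$. For $q=3$ we have $\xi=3/4$ and
$\eta_q=3/2$. The two sides of~\eqref{eq:final} are then as follows, to three
decimal places.
$$\begin{array}{c|c|c|ccc}
 & & \text{right side, }\eps\ne1 & \multicolumn{3}{c}{\text{right side, }\eps=1}\\
q & \text{left side} & s=q & s=2 & s=3 & s=4\\ \hline
4 & 2.079 & 2.058 & 1.623 & 1.748 & 2.039\\
3 & 1.648 & 1.635 & 1.445 & 1.550 &
\end{array}$$
For $\eps\ne1$ the right side increases with $s$, so~\eqref{eq:final} is false
for $q\le4$ and all $s\le q$.

For larger $q$ we have $\eps\ne1$, and it is enough to take $s=q$. By
convexity,
$$\sum_{i=1}^{p-1}\frac1{pm+i}\le\frac{p-1}p\int_{pm}^{pm+p}\frac{dx}x
\qquad(m\ge1),$$
so that $\xi^2(\eta_{pq}-\eta_q)\le\frac12\xi\log p\le\frac12\log p$. Hence
replacing $q$ by $pq$ increases the right side of~\eqref{eq:final} by at most
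$(\frac12+\frac14+\frac14)\log p$, and the left side by exactly $\log p$. By
induction~\eqref{eq:final} is false for every $q$.
\end{proof}

For conductors $1$ and $4$ the theorem includes the three results
of~\cite{Cal}. It leaves no exceptional character when $p=2$ and $s\le4$, or
when $p=3$ and $s\le3$, and it leaves fewer than $ps$ for any $s$. By way of
comparison, one can also combine Lemma~\ref{lem:values} with the linear
independence criterion of Kawashima and Po\"els~\cite{KP}, but that criterion
requires $\log q\gg s\log s$ in place of $q\ge s$.

Our estimates stop short of $q=4$, $s=5$, where the right side
of~\eqref{eq:final} is $2.419$ for the even character of conductor $8$. For
general $p$ the argument needs $\chi$ to have many conjugates over $\Q_p$, and
so it does not decide whether $\zeta_p(3)$ is irrational, or even non-zero,
for every $p$.

\end{document}
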